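\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\YM}{YM}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\begin{document}
\title[Unconditional uniqueness for the Yang-Mills flow]{Unconditional uniqueness of weak solutions of the Yang-Mills flow in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a distributional solution of the Yang-Mills flow on a closed four-manifold is determined by its initial value as soon as its energy is bounded. Continuity and monotonicity of the energy, square integrability of the time derivative and smoothness modulo gauge are not assumed, and all of them follow. A global solution exists for every $L^2$ connection with $L^2$ curvature. The proof combines a comparison estimate for rough solutions with a theorem excluding reverse bubbling. An example shows that uniqueness fails if the curvature is only bounded in weak $L^2$.
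\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian four-manifold and $E\to M$ a real vector bundle of rank $l$, whose structure group $G$ is a closed subgroup of $O(l)$. Fix a smooth connection $D_{ref}$ and write $D_A=D_{ref}+A$, where $A$ is a one-form with values in $Ad\,E$. If $A\in L^2$, the curvature $F_A=F_{ref}+D_{ref}A+A\wedge A$ is defined as a distribution. We say that $A$ has \emph{finite energy} if $A\in L^2$ and $F_A\in L^2$, and we then put
\[
\YM(A)=\int_M|F_A|^2\,dv .
\]
The basic tool for turning energy bounds into bounds on a connection is the following result of \cite{U}.

\medskip
\noindent{\bf Uhlenbeck's gauge fixing theorem.} {\it A smooth connection on the closed unit ball $B\subset\R^4$ with sufficiently small $\|F_A\|_{L^2(B)}$ is gauge equivalent to a connection $d+a$ with $d^*a=0$ and $\|a\|_{W^{1,2}(B)}\le C\|F_A\|_{L^2(B)}$.}
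\medskip

The subject of this paper is the Yang-Mills flow
\begin{equation}\label{YMF}
\frac{\partial A}{\partial t}=-D_A^*F_A
\end{equation}
of Atiyah and Bott \cite{AB}. Global existence was proved by Donaldson \cite{D} in the holomorphic setting, and by R\aa de \cite{Ra1} in dimensions two and three. In dimension four, Struwe \cite{St} constructed local weak solutions with initial values in $W^{1,2}$, and Waldron \cite{W} showed that smooth solutions never blow up in finite time.

We use the distributional formulation, which goes back to \cite{St}. A \emph{weak solution} on $[0,T)$ is a family of connections such that
\begin{equation}\label{class}
A\in L^1(0,T';L^2),\qquad F_A\in L^\infty(0,T';L^2)\qquad\text{for all }T'<T,
\end{equation}
and such that \eqref{YMF} holds in the sense of distributions. After a change on a null set of times, $A$ is continuous with values in distributions, and the equation reads
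\begin{equation}\label{weak}
\int_M\langle A(t)-A(s),\phi\rangle\,dv=-\int_s^t\!\!\int_M\langle F_A,D_A\phi\rangle\,dv\,d\sigma
\end{equation}
for all $0\le s<t<T$ and all smooth $\phi\in\Omega^1(Ad\,E)$. In particular, $A(0)$ is well defined.

Struwe proved uniqueness under an irreducibility assumption. Kozono, Maeda and Naito \cite{KMN} proved uniqueness modulo gauge for sufficiently regular solutions, and Oh and Tataru \cite{OT} proved local well-posedness in $\dot H^1(\R^4)$. Recently Chan and Hong \cite{CH}, building on \cite{CCH,H}, removed the irreducibility assumption: the solutions obtained by Struwe from an initial value in $W^{1,2}$ are unique. These solutions satisfy $\partial_tA\in L^2_tL^2_x$ and $F_A\in C^0_tL^2_x$, and they are smooth modulo gauge for $t>0$. The proof in \cite{CH} relies on this regularity, so it does not apply to a general weak solution.

The distinction matters for the harmonic map flow from surfaces. There, weak solutions are unique if the energy does not increase (Freire \cite{Fr}) or has only small upward jumps (Rupflin \cite{Ru}). But they are not unique in the class of bounded energy, because a bubble can emerge from a point (Topping \cite{To}; Bertsch, Dal Passo and van der Hout \cite{BDH}). We show that the Yang-Mills flow needs no additional condition.

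\begin{thm}\label{main}
Let $M$ be a closed four-manifold.
\begin{enumerate}
\item[(i)] Two weak solutions of \eqref{YMF} on $[0,T)$ with the same initial value coincide.
\item[(ii)] Every weak solution satisfies $A\in W^{1,2}_{loc}([0,T);L^2)$, $F_A\in C^0([0,T);L^2)$ and
\[
\YM(A(t))+2\int_0^t\!\!\int_M|\partial_tA|^2\,dv\,d\sigma=\YM(A(0)).
\]
Moreover, there are a smooth Euclidean bundle $E'$ and a time-independent isometry $S:E'\to E$ of class $W^{1,2}$ such that $S^*(A)$ is a smooth solution on $M\times(0,T)$.
\item[(iii)] Every connection of finite energy is the initial value of a weak solution on $[0,\infty)$.
\end{enumerate}
\end{thm}

Since $S$ need not be continuous, $E'$ need not be isomorphic to $E$. The difference from the harmonic map flow comes from the next theorem, a backward-in-time counterpart of Waldron's result.

\begin{thm}\label{reverse}
Let $A$ be a smooth solution of \eqref{YMF} on $M\times(0,T]$ with $\sup_t\YM(A(t))<\infty$. Then there is a connection $A_0$ of finite energy such that $A(t)\to A_0$ and $F_{A(t)}\to F_{A_0}$ strongly in $L^2$ as $t\to0$.
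\end{thm}

In dimensions $n\ge5$, Gastel \cite{Ga} found examples of non-uniqueness. In dimension four, the space $L^2$ for the curvature in \eqref{class} cannot be replaced by $L^{2,\infty}$, or by any $L^p$ with $p<2$.

\begin{thm}\label{sharp}
On the trivial $SU(2)$-bundle over the round $S^4$ there are two solutions $A^1,A^2\in C^0([0,\infty);L^2)$ of \eqref{weak} with $A^1(0)=A^2(0)$ which are not gauge equivalent for any $t>0$. They satisfy $|A^i|\le C/d$ and $|F_{A^i}|\le C/d^2$, where $d$ is the distance to a pair of antipodal points.
\end{thm}

The first key idea is to compare two solutions $A$ and $B$ by a linear equation. They induce a connection on the bundle of homomorphisms, with curvature $\cF$. If a homomorphism $u$ solves $\partial_tu+\nabla^*\nabla u=0$, then formally $\omega=\nabla u$ solves
\begin{equation}\label{comm}
\partial_t\omega+\nabla^*\nabla\omega=\cF\#\omega+Rm\#\omega .
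\end{equation}
When $u(0)=I$ and $A(0)=B(0)$, this suggests $\omega=0$, hence $u=I$ and $A=B$. The identity \eqref{comm} is elementary. It parallels the commutation of the gradient with the heat operator under the Ricci flow, and related computations appear in \cite{ABT,OT}. The work lies in justifying it in the class \eqref{class}. For this we discretize time and use truncated test functions, in the spirit of \cite{BG}. We also extend Uhlenbeck's theorem to all connections of finite energy. In the theory of weak connections \cite{PR,CR}, the existence of local Sobolev gauges is part of the definition, so it cannot be quoted from there.

The second key idea is an induction on scales for the second moment $\int|x|^2|F_A|^2$, which proves Theorem \ref{reverse}. The second moment identity, and the separate treatment of the tangential curvature and the radial part of $D_A^*F_A$, are due to Waldron \cite{W}, following R\aa de \cite{Ra2}. We use them on the paraboloids $|x|\le y\sqrt t$, where the second moment starts from zero.

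In Section 2 we collect known facts on smooth solutions. Section 3 contains the gauge fixing theorem and Section 4 the comparison estimate. Theorems \ref{reverse}, \ref{main} and \ref{sharp} are proved in Sections 5, 6 and 7, respectively.

\section{Preliminary results}

We write $\|\cdot\|_p$ for the norm of $L^p(M)$, $(\cdot,\cdot)$ for the $L^2$ pairing, and $\#$ for bilinear maps with bounded coefficients. Radii of balls are at most a small constant depending on $M$. Unless stated otherwise, constants depend only on $M$ and the ranks of the bundles.

The orthogonal projection $\End E\to Ad\,E$ is parallel for every $G$-connection, so \eqref{weak} holds for all $\End E$-valued $\phi$. Hence a weak solution for $G$ is a weak solution for $O(l)$. Until the end of Section 6, a connection means any metric connection on a Euclidean bundle, and frames are orthonormal.

Let $u\in W^{1,2}\cap L^\infty$, and let $\alpha\in L^2$ be a form with $d\alpha\in L^1$. Mollifying $u$ shows that $d(u\alpha)=du\wedge\alpha+u\,d\alpha$, and similarly for $d^*$. If $A$ has finite energy, then $dA\in L^1$ locally, and therefore $D_A\nabla_Au=F_Au$. The same approximation extends \eqref{weak} to $\phi\in W^{1,2}\cap L^\infty$ whenever $A(s),A(t)\in L^2$. It follows that the curvature and the equation transform as usual under time-independent isometries of class $W^{1,2}$.

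For a smooth solution put $F=F_A$ and $\tau=D_A^*F_A$. Then $D_A^*\tau=0$ and
\begin{equation}\label{evol}
(\partial_t+\nabla^*\nabla)F=F\#F+Rm\#F,\qquad(\partial_t+\nabla^*\nabla)\tau=F\#\tau+Rm\#\tau .
\end{equation}
With $|F|^2=\sum_{i<j}|F_{ij}|^2$, the tensor $\Theta_{ij}=\langle F_{ik},F_{jk}\rangle-\frac12|F|^2g_{ij}$ is trace free, and $|\operatorname{div}\Theta|\le C|F||\tau|$. For smooth $w(x,t)$ we have (see \cite[Section 2]{W})
\begin{equation}\label{energy}
\frac12\frac d{dt}\int_M|F|^2w+\int_M|\tau|^2w=\int_M\Big(\frac12|F|^2\partial_tw+\Theta_{ij}\nabla^i\nabla^jw\Big).
\end{equation}
We quote two results from \cite[Theorem 1.1, Corollary 1.2 and Proposition 3.1]{W}.

\begin{lem}\label{global}
Every smooth connection is the initial value of a smooth solution on $M\times[0,\infty)$, and every smooth solution on $M\times[0,T)$ extends smoothly for all time.
\end{lem}

\begin{lem}\label{epsreg}
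There is $\eps_0>0$ such that the following holds. If a smooth solution satisfies $\int_{B_R(x)}|F|^2\le\eps_0$ at all times in $[t-R^2,t]$, then, with $P=B_R(x)\times[t-R^2,t]$ and $k\geq0$,
\[
|\nabla^kF|(x,t)\le C_kR^{-3-k}\|F\|_{L^2(P)},\qquad|\nabla^k\tau|(x,t)\le C_kR^{-3-k}\|\tau\|_{L^2(P)} .
\]
\end{lem}

Using a cut-off function in \eqref{energy} and then Lemma \ref{epsreg}, we obtain the following.

\begin{lem}\label{short}
Let $A$ be a smooth solution with $\YM(A(0))\le\Lambda$ and $\int_{B_R(x)}|F(0)|^2\le\eps\le\eps_0/2$ for all $x$. There is $\sigma_0=\sigma_0(R,\Lambda,\eps)\in(0,1]$ such that, for all $x$ and $0<t\le\sigma_0$,
\[
\int_{B_{R/2}(x)}|F(t)|^2\le2\eps,\qquad|\nabla^kF(t)|\le C_kt^{-1-k/2}.
\]
\end{lem}

\section{A gauge fixing theorem for connections of finite energy}

Let $A$ and $B$ be $L^2$ connections on bundles $E$ and $E'$ of rank $l$. For a section $u$ of $\Hom(E',E)$ put $\nabla u=\nabla_A\circ u-u\circ\nabla_B$. We call $u$ a \emph{contraction} if $u\in W^{1,2}$ and its operator norm is at most $1$ almost everywhere. Its Hilbert-Schmidt norm then satisfies $|u|^2\le l$, with equality exactly where $u$ is an isometry. Define
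\[
\dist(A,B)=\inf\Big\{\int_M\big(|\nabla u|+l-|u|^2\big)\,dv:\ u\text{ is a contraction}\Big\}.
\]
Transposing $u$ shows that this quantity is symmetric. Our first step uses averaging over the centre of a radial gauge, as in \cite{TT}.

\begin{lem}\label{radial}
If $A$ has finite energy, then on each ball $U$ of radius $r$ there is a $W^{1,2}$ frame $S$ with $\|\nabla_AS\|_{L^2(U)}\le Cr\|F_A\|_{L^2(U)}$.
\end{lem}

\begin{proof}
We work in normal coordinates and a smooth trivialization. The mollifications $A_k$ of $A$ satisfy $A_k\to A$ in $L^2(U)$ and $F_{A_k}\to F_A$ in $L^1(U)$. For $y\in U$ put $T_yf(x)=r\int_0^1f(y+\theta(x-y))\,d\theta$. The frame $S_k$ obtained by $A_k$-parallel transport along rays from $y$ satisfies $|\nabla_{A_k}S_k|\le CT_y|F_{A_k}|$. One of $\theta$ and $1-\theta$ is at least $1/2$, so a change of variables gives
\[
\frac1{|U|}\int_U\|T_yf\|_{L^q(U)}^q\,dy\le Cr^q\|f\|_{L^q(U)}^q,\qquad q=1,2.
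\]
Hence we can choose $y$ with $\|T_y|F_A|\|_{L^2(U)}\le Cr\|F_A\|_{L^2(U)}$ and, along a subsequence, $T_y|F_{A_k}-F_A|\to0$ in $L^1(U)$. Then $S_k$ is bounded in $W^{1,1}$, and a subsequence converges almost everywhere to a frame $S$ with $|\nabla_AS|\le CT_y|F_A|$.
\end{proof}

We now glue these frames. Approximation on a grid is also used in \cite{PR}, and the description of a connection by a projection is that of \cite{NR}.

\begin{lem}\label{smoothing}
Let $A$ have finite energy. For small $h>0$ there are a smooth bundle $E_h$ of rank $l$, a smooth connection $B_h$ on $E_h$ and a contraction $u_h:E_h\to E$ such that
\[
\|\nabla u_h\|_2\to0,\qquad\int_M(l-|u_h|^2)\to0\qquad\text{as }h\to0,
\]
and $\int_{B_r(x)}|F_{B_h}|^2\le C\int_{B_{r+21h}(x)}|F_A|^2$ for all $x$ and $r$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_N$ be a maximal $h$-separated set. Choose $\phi_i\in C_0^\infty(B_{2h}(x_i))$ with $\sum\phi_i^2=1$ and $|d\phi_i|\le C/h$. Let $S_i$ be the frame of Lemma \ref{radial} on $B_{10h}(x_i)$, and put $\delta_k=\|F_A\|_{L^2(B_{20h}(x_k))}$. Then $\sum\delta_k^2\le C\YM(A)$, and $\max\delta_k\to0$ as $h\to0$.

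For $d(x_i,x_j)<6h$, let $c_{ij}$ be the mean of the matrix $S_i^TS_j$ over $B_h(x_i)\cup B_h(x_j)$. Define an isometric embedding and a smooth symmetric block matrix by
\[
W=(\phi_iS_i^T)_i:E\to\R^{lN},\qquad p=(\phi_i\phi_jc_{ij})_{i,j}.
\]
Fix $k$ and put $K=B_h(x_k)$. On $K$ only the boundedly many indices with $d(x_i,x_k)<3h$ occur. For these, $|d(S_i^TS_j)|\le|\nabla_AS_i|+|\nabla_AS_j|$. Poincar\'e's inequality on $B_{4h}(x_k)$ therefore gives
\[
\|S_i^TS_j-c_{ij}\|_*\le C\delta_k,\qquad\text{where }\|v\|_*^2=h^{-4}\int_K(|v|^2+h^2|dv|^2).
\]
Choose $y\in K$ with $|S_i^TS_j(y)-c_{ij}|\le C\delta_k$ for all these $i,j$. Put
\[
W_0=\big(\phi_i\cdot(S_i^TS_k)(y)\big)_i:\R^l\to\R^{lN},\qquad p_0=W_0W_0^T .
\]
Then $W_0^TW_0=I$ and $W_0^TdW_0=\sum\phi_id\phi_i\,I=0$. Moreover $\|WS_k-W_0\|_*\le C\delta_k$, and $|p-p_0|+h|dp-dp_0|\le C\delta_k$ on $K$.

Thus $p$ is everywhere close to a projection of rank $l$. The spectral projection $\Pi$ of $p$ for the interval $(\frac12,\infty)$ is a smooth function of $p$, so
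\[
|\Pi-p_0|+h|d\Pi-dp_0|\le C\delta_k\quad\text{on }K.
\]
Let $E_h$ be the range of $\Pi$, with the connection $B_h=\Pi\,d$. Its curvature is $\Pi\,d\Pi\wedge d\Pi\,\Pi$. The same expression for $p_0$ vanishes, because $W_0$ is a parallel frame of the range of $p_0$. Hence $|F_{B_h}|\le C\delta_kh^{-2}$ on $K$, and summing over $k$ gives the curvature estimate.

Let $u_h$ be the restriction of $W^T$ to $E_h$. Then $\nabla u_h=\nabla_A(W^T\Pi)\Pi$. On $K$ we have $W^T\Pi=S_kQ$ with $Q=(WS_k)^T\Pi$, and $\|Q-W_0^T\|_*\le C\delta_k$. Since $dW_0^Tp_0=0$, we have $|dW_0^T\Pi|\le C\delta_k/h$. Together with the bound on $\nabla_AS_k$, this yields
\[
\int_K|\nabla u_h|^2\le Ch^2\delta_k^2,\qquad\int_K(l-|u_h|^2)=\int_K(|W_0|^2-|Q|^2)\le Ch^4\delta_k .
\]
Summing over $k$ completes the proof.
\end{proof}

\begin{lem}\label{limit}
Let $A$ and $B_k$ be $L^2$ connections, and let $u_k$ be contractions with $\int_M(|\nabla u_k|+l-|u_k|^2)\to0$. Suppose that on a ball $U$ there are $W^{1,2}$ frames $S_k$ in which $B_k=d+b_k$, and that $b_k\rightharpoonup b$ in $L^2(U)$. Then a subsequence of $u_kS_k$ converges almost everywhere to a $W^{1,2}$ frame in which $A=d+b$.
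\end{lem}

\begin{proof}
In a smooth trivialization of $E$, the maps $v_k=u_kS_k$ satisfy $dv_k+Av_k-v_kb_k\to0$ in $L^1$. So they are bounded in $W^{1,1}\cap L^\infty$, and a subsequence converges almost everywhere and in $L^2$. The limit $v$ is orthogonal and satisfies $dv=vb-Av\in L^2$.
\end{proof}

\begin{thm}\label{gauge}
There is $\eps_1>0$ such that, if $A$ has finite energy and $\int_{B_{2r}(x)}|F_A|^2\le\eps_1$, then on $B_r(x)$ there is a $W^{1,2}$ frame in which $A=d+a$ with
\[
r^{-1}\|a\|_{L^2(B_r(x))}+\|\nabla a\|_{L^2(B_r(x))}\le C\|F_A\|_{L^2(B_{2r}(x))}.
\]
\end{thm}

\begin{proof}
Apply Uhlenbeck's theorem in normal coordinates to the connections $B_h$ of Lemma \ref{smoothing}. Pass to a weak limit in $W^{1,2}$ and use Lemma \ref{limit}.
\end{proof}

\begin{lem}\label{lsc}
Let $A$ and $B_k$ have finite energy, with $\dist(A,B_k)\to0$.
\begin{enumerate}
\item[(a)] If the measures $|F_{B_k}|^2dv$ converge weakly to a finite measure $\mu$, then $|F_A|^2dv\le\mu$.
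\item[(b)] If the $B_k$ are smooth and $|\nabla^jF_{B_k}|\le C_j$ for all $j$, then there are a smooth bundle $E'$ and a $W^{1,2}$ isometry $S:E'\to E$ such that $S^*(A)$ is smooth and satisfies the same bounds.
\end{enumerate}
\end{lem}

\begin{proof}
(a) All but finitely many points are centres of balls with $\mu(\overline{B}_{2r})<\eps_1$. On $B_r$, Theorem \ref{gauge} gives connection forms $b_k$, a subsequence of which converges weakly in $W^{1,2}$ to some $b$. Then $F_{b_k}\rightharpoonup F_b$ in $L^2$, and $|F_b|=|F_A|$ by Lemma \ref{limit}. This proves the inequality outside a finite set, which is null for $|F_A|^2dv$.

(b) In radial gauges on the balls of a finite cover, the connection forms of $B_k$ are bounded in every $C^j$. By Lemma \ref{limit}, there are $W^{1,2}$ frames $S_i$ in which $A$ has smooth connection forms $b_i$. The transition functions $S_{ij}=S_i^TS_j$ satisfy $dS_{ij}=S_{ij}b_j-b_iS_{ij}$, so they are smooth. They define $E'$.
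\end{proof}

\begin{lem}\label{weitz}
Let $A$ have finite energy, and let $\omega$ be an $E$-valued one-form with $\omega,D_A\omega,D_A^*\omega\in L^2$. Then $\nabla_A\omega\in L^2$. For every one-form $\zeta$ with $\zeta,\nabla_A\zeta\in L^2$,
\begin{equation}\label{W}
(D_A\omega,D_A\zeta)+(D_A^*\omega,D_A^*\zeta)=(\nabla_A\omega,\nabla_A\zeta)+(F_A\#\omega+Rm\#\omega,\zeta).
\end{equation}
\end{lem}

\begin{proof}
By Theorem \ref{gauge}, we may work on a small ball where $A=d+a$, with $a\in W^{1,2}$ and $\|a\|_{L^4}$ as small as we wish. Extend $a$ by zero and multiply $\omega$ by a cut-off function. Then $P\omega\in L^2$, where $P=d+d^*+i+a\#$ acts on complexified vector-valued forms on $M$. Since $a\#\omega\in L^{4/3}$, elliptic regularity gives $\omega\in W^{1,4/3}$. The operator $d+d^*+i:W^{1,q}\to L^q$ is invertible for $1<q<\infty$. By Sobolev's inequality, so is $P$ for $q=4/3$ and $q=2$. Hence $\omega\in W^{1,2}$.

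In the same frames $\zeta\in W^{1,2}$. Thus \eqref{W} follows from the Weitzenb\"ock formula, using a partition of unity and smooth approximation of $a,\omega,\zeta$ in $W^{1,2}$.
\end{proof}

\section{A comparison estimate for weak solutions}

Let $V\to M$ be a bundle associated with an orthogonal representation of a compact group. Let $\cK\subset V$ be the bundle of convex sets associated with an invariant compact convex subset of the fibre. In the main example, $V=\Hom(E',E)$ and $\cK$ is the unit ball of the operator norm.

Let $0<t-s\le1$. We consider connections $\cA(\sigma)$, $s\le\sigma\le t$, on $V$ with this structure group and with curvature $\cF$. We assume that $\cA\in L^1(s,t;L^2)$, that $\cA(s)$ and $\cA(t)$ have finite energy, and that
\begin{equation}\label{forced}
\partial_\sigma\cA=-D_{\cA}^*H,\qquad\|\cF(\sigma)\|_2+\|H(\sigma)\|_2\le\Lambda\quad\text{for a.e. }\sigma .
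\end{equation}
Here $H$ is an $\End V$-valued two-form, and the equation is understood as in \eqref{weak}. In this section $C$ may also depend on $\Lambda$ and $\cK$.

\begin{lem}\label{compare}
Let $u_0\in W^{1,2}$ be a section of $\cK$ with $\delta:=\|\nabla_{\cA(s)}u_0\|_2\le1$. There are $W^{1,2}$ sections $u^{(k)}$ of $\cK$ and a number $m\ge0$ such that
\begin{equation}\label{concl}
\limsup_k\|\nabla_{\cA(t)}u^{(k)}\|_1\le m,\qquad\limsup_k\big(\|u_0\|_2^2-\|u^{(k)}\|_2^2\big)\le Cm^{1/3},
\end{equation}
and the following hold, with $\eps_2>0$ depending only on $M$ and the rank of $V$.
\begin{enumerate}
\item[(a)] $m\le C(\delta+\sqrt{t-s})^{1/2}$.
\item[(b)] If $H=\cF$ and $\int_{B_R(x)}|\cF(\sigma)|^2\le\eps_2$ for all $x$ and a.e. $\sigma$, then $m\le C_R\,\delta$.
\item[(c)] If, in addition to the hypotheses of (b), $\delta=0$ and $\cA\in L^\infty(s,t;L^2)$, then $\nabla_{\cA(t)}u_0=0$.
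\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1. Discretization.} Let $h=(t-s)/(N+1)$. Put $t_0=s$, $t_N=t$ and $t_n=s+(n+\theta)h$ for $0<n<N$, where $\theta\in(0,1)$. The intervals $I_n=(t_{n-1},t_n]$ have lengths $h_n\in[h,2h]$. A subscript $n$ on $\cA,\cF,\nabla,D$ refers to the time $t_n$.

By averaging over $\theta$ and using the continuity of translations in Bochner spaces, we can choose $\theta=\theta(h)$ so that
\begin{equation}\label{grid}
\sum_n\int_{I_n}\big(\|\cA(\sigma)-\cA_n\|_2+\|\cA(\sigma)-\cA_{n-1}\|_2+\|\cF(\sigma)-\cF_n\|_2^2\big)\,d\sigma\to0
\end{equation}
as $h\to0$. We may also require the interior points $t_n$ to avoid the exceptional null sets of the hypotheses.

Let $u_n$ be the unique minimizer of $h_n\|\nabla_nu\|_2^2+\|u-u_{n-1}\|_2^2$ among $u\in L^2$ with $\nabla_nu\in L^2$. The nearest point projection onto $\cK$ is equivariant and $1$-Lipschitz, so it increases neither term. Hence $u_n$ is a section of $\cK$, and $u_n\in W^{1,2}\cap L^\infty$. The form $\omega_n=\nabla_nu_n$ satisfies
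\begin{equation}\label{euler}
D_n\omega_n=\cF_nu_n,\qquad h_nD_n^*\omega_n=u_{n-1}-u_n .
\end{equation}
By Lemma \ref{weitz}, $\nabla_n\omega_n\in L^2$. Testing the second equation with $u_n$ gives
\begin{equation}\label{diss}
\|u_0\|_2^2-\|u_N\|_2^2=\sum_n\|u_n-u_{n-1}\|_2^2+2\sum_nh_n\|\omega_n\|_2^2\le C .
\end{equation}
We write $\omega$ for the function equal to $\omega_n$ on $I_n$, and $\iint$ for integration over $M\times(s,t)$. We take for $u^{(k)}$ the sections $u_N$ as $h\to0$, and put
\[
m=\limsup_{h\to0}\max_{n\ge1}\|\omega_n\|_1 .
\]
The first inequality in \eqref{concl} is then clear.

\emph{Step 2. The basic inequality.} For $L\ge1$ and $0<\alpha\le1$, define $\psi$ by $\psi(0)=0$ and $\psi'(r)=\min(r,r^\alpha,L^\alpha)$. The function $\Psi(\omega)=\psi(|\omega|)$ is convex, and
\begin{equation}\label{psi}
\tfrac12\min(r,r^2)\le\psi(r)\le\min(r^2,Lr),\qquad r\psi'(r)\le2\psi(r).
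\end{equation}
Put $\zeta_n=\Psi'(\omega_n)$ and $q_n=\langle\nabla_n\omega_n,\nabla_n\zeta_n\rangle$. Then $|\zeta_n|\le L^\alpha$ and $\zeta_n\in W^{1,2}$. The eigenvalues of $\Psi''$ are $\psi''(r)$ and $\psi'(r)/r$, and they lie in $[0,1]$. It follows that
\begin{equation}\label{q}
q_n\ge|\nabla_n\zeta_n|^2,\qquad q_n\ge\alpha\frac{\psi'(|\omega_n|)}{|\omega_n|}|\nabla_n\omega_n|^2\quad\text{where }|\omega_n|<L .
\end{equation}

We pair $\zeta_n$ with the identity
\[
\omega_n-\omega_{n-1}=\nabla_n(u_n-u_{n-1})+(\cA_n-\cA_{n-1})u_{n-1}.
\]
By convexity, the left side gives at least $\int\Psi(\omega_n)-\int\Psi(\omega_{n-1})$. By \eqref{euler}, the first term on the right gives $-h_n(D_n^*\omega_n,D_n^*\zeta_n)$. For the second term, use \eqref{forced} with the test form $\zeta_n\otimes u_{n-1}\in W^{1,2}\cap L^\infty$. The result is
\[
-\int_{I_n}\Big[(Hu_{n-1},D_{\cA(\sigma)}\zeta_n)+(H\#\nabla_{\cA(\sigma)}u_{n-1},\zeta_n)\Big]\,d\sigma .
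\]
Here we replace $D_{\cA(\sigma)}\zeta_n$ by $D_n\zeta_n$, and $\nabla_{\cA(\sigma)}u_{n-1}$ by $\omega_{n-1}$. Since $u_{n-1}$ and $\zeta_n$ are bounded, \eqref{grid} shows that the total error is $L\,o(1)$. Here and below, $o(1)\to0$ as $h\to0$, uniformly in $L$ and $\alpha$.

Next write $Hu_{n-1}=D_n\omega_n+Z$ on $I_n$, where
\[
Z=(H-\cF)u_{n-1}+\cF(u_{n-1}-u_n)+(\cF-\cF_n)u_n .
\]
By \eqref{diss}, the step function $u_{n-1}-u_n$ tends to zero in measure, and it is bounded. Hence $\iint|Z|^2\le C\iint|H-\cF|^2+o(1)$. By \eqref{q},
\[
|(Z,D_n\zeta_n)|\le\tfrac12\int_Mq_n+C\|Z\|_2^2 .
\]
We apply \eqref{W} to the two terms containing $D_n^*\omega_n$ and $D_n\omega_n$. In the resulting curvature term we replace $\cF_n$ by $\cF(\sigma)$, at a total cost $L\,o(1)$ by \eqref{grid} and \eqref{diss}. With $\Phi=1+|\cF|+|H|$, we obtain for every $j\le N$
\begin{equation}\label{basic}
\begin{aligned}
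\int_M\Psi(\omega_j)+\frac12\sum_{n\le j}h_n\int_Mq_n
\le{}&\int_M\Psi(\omega_0)+C\iint|H-\cF|^2+L\,o(1)\\
&+C_0\sum_{n\le j}\int_{I_n}\!\int_M\Phi\,(|\omega_n|+|\omega_{n-1}|)\,|\zeta_n| .
\end{aligned}
\end{equation}
The constant $C_0$ depends only on $M$ and the rank of $V$.

\emph{Step 3. Proof of (a) and \eqref{concl}.} Take $\alpha=1$. By \eqref{psi}, \eqref{diss} and the Cauchy-Schwarz inequality, the right side of \eqref{basic} is at most $CL(\delta+\sqrt{t-s})$ for small $h$ and all $L\ge1$. For $L=1$ this proves (a), since \eqref{psi} gives
\begin{equation}\label{L1}
\|\omega_j\|_1\le C\Big(\int_M\Psi(\omega_j)\Big)^{1/2}+C\int_M\Psi(\omega_j).
\end{equation}
For general $L$, it follows from \eqref{q} that
\begin{equation}\label{trunc}
\iint_{|\omega|<L}|\nabla\omega|^2\le CL .
\end{equation}
Let $0\le\chi\le1$ be equal to $1$ on $[L,2L]$ and supported in $(L/2,4L)$, with $|\chi'|\le C/L$. Since $u_n$ is bounded,
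\[
\int_M\chi(|\omega_n|)|\omega_n|^2=\big(u_n,D_n^*(\chi(|\omega_n|)\omega_n)\big)\le C\int_{L/2<|\omega_n|<4L}|\nabla_n\omega_n| .
\]
By \eqref{diss}, the set $\{|\omega|>L/2\}$ has measure at most $CL^{-2}$. Integrating in time and using \eqref{trunc}, we get $\iint_{L\le|\omega|\le2L}|\omega|^2\le CL^{-1/2}$. A dyadic sum yields
\begin{equation}\label{tail}
\iint_{|\omega|\ge L}|\omega|^2\le CL^{-1/2}\qquad\text{for all }L\ge1 .
\end{equation}
Consequently
\begin{equation}\label{L2}
\limsup_{h\to0}\iint|\omega|^2\le\inf_{L\ge1}\big(Lm+CL^{-1/2}\big)\le Cm^{1/3}.
\end{equation}
Where $|\omega_n|<L$, we use $|u_n-u_{n-1}|\le Ch|\nabla_n\omega_n|$ and \eqref{trunc}. Elsewhere we use $|u_n-u_{n-1}|\le C$ and \eqref{tail}. This gives
\[
\sum_n\|u_n-u_{n-1}\|_2^2\le ChL+Ch^{-1}L^{-5/2},
\]
which tends to zero for $L=h^{-1/2}$. Now \eqref{diss} and \eqref{L2} prove \eqref{concl}.

\emph{Step 4. Proof of (b).} Take $\alpha=1/8$ and put $z_n=\psi(\min(|\omega_n|,L))^{1/2}$. By \eqref{psi} and \eqref{q},
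\[
|\nabla z_n|^2\le16q_n,\qquad z_n^2\le\Psi(\omega_n)\le z_n^2+L^{1/8}|\omega_n|\mathbf 1_{\{|\omega_n|\ge L\}} .
\]
The monotonicity of $\psi'$ and \eqref{psi} give
\[
(|\omega_n|+|\omega_{n-1}|)|\zeta_n|\le4\Psi(\omega_n)+2\Psi(\omega_{n-1}).
\]
Cover $M$ by balls of radius $R$ with bounded overlap. The H\"older and Sobolev inequalities imply, for a.e. $\sigma$ and all $z\in W^{1,2}(M)$,
\[
\int_M\Phi z^2\le C_1\eps_2^{1/2}\int_M|\nabla z|^2+C_R\int_Mz^2 ,
\]
with $C_1$ depending only on $M$.

We insert these estimates in the last term of \eqref{basic}. For small $\eps_2$, the gradient terms are absorbed by the left side. By \eqref{tail}, the sets where $|\omega_n|\ge L$ contribute at most $CL^{1/8}L^{-1/4}$. The term containing $\omega_0$ in the sum is $L\,o(1)$. Therefore
\[
\int_M\Psi(\omega_j)\le\delta^2+C_R\sum_{1\le n\le j}h_n\int_M\Psi(\omega_n)+CL^{-1/8}+L\,o(1).
\]
Apply the discrete Gronwall inequality and \eqref{L1}. Letting first $h\to0$ and then $L\to\infty$, we obtain $m\le C_R\delta$.

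\emph{Step 5. Proof of (c).} Now $m=0$, so $\iint|\omega|^2\to0$ by \eqref{L2}. For a smooth section $\xi$, the norms $\|\nabla_n\xi\|_2$ are bounded. Thus \eqref{euler} gives
\[
(u_N-u_0,\xi)=-\sum_nh_n(\omega_n,\nabla_n\xi)\to0 .
\]
Hence $u_N\rightharpoonup u_0$ in $L^2$, while $\nabla_{\cA(t)}u_N\to0$ in $L^1$. It follows that $\nabla_{\cA(t)}u_0=0$.
\end{proof}

\section{Absence of reverse bubbling}

In this section $A$ is as in Theorem \ref{reverse}, with $\YM(A(t))\le\cE_0$. By \eqref{energy}, $\eta(t):=\|\tau\|_{L^2(M\times(0,t))}$ is finite, and so it tends to zero with $t$. Integrating by parts once in \eqref{energy}, we find for $\chi\in C^\infty(M)$ and $0<t'<t$
\[
\Big|\int_M\chi|F(t)|^2-\int_M\chi|F(t')|^2\Big|\le2\|\chi\|_\infty\eta(t)^2+C\|\nabla\chi\|_\infty\sqrt{t\cE_0}\,\eta(t).
\]
Therefore $|F(t)|^2dv$ converges weakly to a measure $\mu$ as $t\to0$. Let $t'\to0$ and use cut-off functions at the scale $\sqrt t$. For every $x_0\in M$ and every fixed $y>0$, this gives
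\begin{equation}\label{atom}
\lim_{t\to0}\int_{B_{y\sqrt t}(x_0)}|F(t)|^2=\mu(\{x_0\}).
\end{equation}

\begin{lem}\label{noatom}
The measure $\mu$ has no atoms.
\end{lem}

\begin{proof}
\emph{Step 1. Rescaling.} Fix $x_0$, take normal coordinates $x$ at $x_0$, and put $r=|x|$. For $0<\lambda\le\lambda_0$, pull $A$ back by $(x,t)\mapsto(\lambda x,\lambda^2t)$. This gives a solution on $B_4\times(0,1]$, for a metric satisfying
\begin{equation}\label{metric}
|g_{ij}-\delta_{ij}|+r|\partial g|+r^2|\partial^2g|\le C\lambda_0^2r^2 .
\end{equation}
With suprema taken over all these solutions, define for $0<y\le1$
\begin{align*}
\cM(y)&=\sup\Big(\int_{B_y}r^2|F(1)|^2+\int_0^1\!\!\int_{B_{y\sqrt t}}r^2|\tau|^2\Big),\\
e(y)^2&=\sup\int_{1/2}^1\!\int_{y\le r\le2y}|F|^2 .
\end{align*}
For $y\le1/2$ put $e^*(y)=\sup_{y/2\le y'\le2y}e(y')$. The family of solutions is closed under further rescaling by factors at most $1$. Hence, for each of its members,
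\begin{equation}\label{scal}
\int_{B_{y\sqrt t}}r^2|F(t)|^2\le t\cM(y),\qquad\int_{1/8}^1\!\int_{y/2\le r\le2y}|F|^2\le Ce^*(y)^2 .
\end{equation}

Use \eqref{energy} with $w=r^2\varphi(r/(y\sqrt t))$, where $\varphi\ge0$ equals $1$ on $[0,1]$ and vanishes beyond $2$. Then $\int|F|^2w\le Ct\cE_0\to0$ as $t\to0$. On $B_{y\sqrt t}$ we have $\nabla^2w=2g+O(\lambda_0^2r^2)$, and $\Theta$ is trace free. On the remaining annulus, $|\partial_tw|+|\nabla^2w|\le C$. Split $(0,1]$ into dyadic intervals and rescale each of them to $[\frac12,1]$. We obtain
\begin{equation}\label{moment}
\cM(y)\le Ce^*(y)^2+C\lambda_0^2\cM(y),\qquad\text{so}\qquad\cM(y)\le Ce^*(y)^2
\end{equation}
for $y\le1/2$, if $\lambda_0$ is small.

Let $\eps>0$ be small, to be fixed later. The constants $C$ below depend only on $M$ and $l$. By \eqref{atom}, the energy in $B_4\setminus B_\theta$ tends to zero with $\lambda_0$, uniformly for $\frac12\le t\le1$, for each fixed $\theta>0$. The ball $B_\theta$ contributes at most $\theta^2\cE_0$ to the second moment. So we can choose $\lambda_0$ such that $\eta(\lambda_0^2)\le\eps^2$ and
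\begin{equation}\label{base}
\cM(y)\le\eps^4y^4,\qquad e(y)\le\eps^3y^2\qquad\text{for }\eps/8\le y\le1 .
\end{equation}
We claim that
\begin{equation}\label{claim}
\cM(y)\le\eps^4y^4\qquad\text{for all }0<y\le1 .
\end{equation}
By induction, it suffices to assume this for $y\ge\rho$, where $\rho\le\eps/8$, and to prove it for $\rho/2\le y\le\rho$.

\emph{Step 2. Interior estimates.} Put
\[
y_0=\eps\rho^2,\qquad\beta(y)=\rho^2+y^2,\qquad b(y)=\frac{\rho^4}{y^2}+y^2,\qquad v(y)=\frac{y_0}y+\frac y\eps .
\]
Then $\beta\le2b$. On $[y_0,\eps]$ we have $v\le2$ and $y^2+\eps^2\beta/y\le2\eps v$, and moreover $\int_{y_0}^\eps v\,dy/y\le2$. Define the finite number
\[
N=\sup_{y_0/2\le y\le2\eps}\frac{e(y)}{b(y)} .
\]
Thus $e^*\le4Nb$ on $[y_0,\eps]$. Our aim is to show that $N\le C\eps^3$.

The induction hypothesis gives $\cM(y)\le\eps^4\beta(y)^2$ for all $y\le1$. Let $y\le4\eps$ and $U_y=\{y/2\le r\le2y\}$. Using \eqref{scal} and $\cM(6y)$, we get
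\begin{equation}\label{ann}
\sup_{1/8\le t\le1}\int_{U_y}|F|^2+\int_{1/8}^1\!\int_{U_y}|\tau|^2\le C\eps^4\frac{\beta(y)^2}{y^2}.
\end{equation}
For $y_0\le y\le\eps$ the right side is at most $C\eps^2$. So Lemma \ref{epsreg} applies, with $R=y/4$, at points with $r=y$ and $t\ge1/4$. Write
\[
[Z]_y^2=\int_{1/4}^1\sup_{r=y}|Z|^2\,dt .
\]
Integrating the squares of the estimates of that lemma in time, we obtain for $k\le2$ and $y_0\le y\le\eps$
\begin{gather}
y^2|F|\le C\eps v(y)\qquad\text{for }r=y,\ t\ge1/4,\label{i1}\\
y^{2+k}[\nabla^kF]_y\le Ce^*(y),\qquad y^{3+k}[\nabla^k\tau]_y\le C\eps^2\min(\beta(y),y).\label{i2}
\end{gather}
The last bound uses both \eqref{ann} and $\eta(\lambda_0^2)\le\eps^2$.

From now on, $\nabla$ couples $A$ with the Euclidean connection, $\Delta=\nabla_i\nabla_i$, and norms and the Hodge star are Euclidean. By \eqref{metric}, the estimates \eqref{i1} and \eqref{i2} remain valid. By \eqref{evol} and \eqref{metric},
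\begin{gather*}
|(\partial_t-\Delta)Z|\le C|F||Z|+C\sum_{k\le2}r^k|\nabla^kZ|\qquad\text{for }Z=F\text{ and }Z=\tau,\\
|\nabla_i\tau_i|\le C(r|\tau|+r^2|\nabla\tau|),\qquad|\tau_j+\nabla_iF_{ij}|\le C(r|F|+r^2|\nabla F|).
\end{gather*}

\emph{Step 3. Two differential inequalities.} Define
\[
X_j=x_iF_{ij},\qquad Y_j=x_i(*F)_{ij},\qquad\xi=x_i\tau_i .
\]
The one-forms $X$ and $Y$ are tangent to the spheres $\partial B_r$, and $|X|^2+|Y|^2=r^2|F|^2$. The Bianchi identity gives $\nabla_jY_j=0$ and $\Delta Y_j=x_i\Delta(*F)_{ij}$. Also $\Delta\xi=x_i\Delta\tau_i+2\nabla_i\tau_i$.

Let $\chi(t)$ be a cut-off function which vanishes for $t\le1/4$ and equals $1$ for $t\ge1/2$. By Step 2, on $[y_0,\eps]$,
\begin{equation}\label{source}
y^3[(\partial_t-\Delta)(\chi Y)]_y\le C\eps Nvb,\qquad y^4[(\partial_t-\Delta)(\chi\xi)]_y\le C\eps^3v\beta .
\end{equation}

For $Z=\chi Y$ or $Z=\chi\xi$, put
\[
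z(y)^2=\int_{1/4}^1\!\int_{S^3}|Z(y\theta,t)|^2\,d\theta\,dt .
\]
Integrate the identity $\frac12\Delta|Z|^2=|\nabla Z|^2+\langle Z,\Delta Z\rangle$ in $\theta$ and $t$. The integral of $\langle Z,\partial_tZ\rangle$ is nonnegative, and the integral of $|\nabla_rZ|^2$ is at least $(z')^2$. Where $z>0$, we conclude that
\begin{equation}\label{ode}
z''+\frac3yz'\ge\frac1z\int_{1/4}^1\!\int_{S^3}|\nabla^{tan}Z|^2-C[(\partial_t-\Delta)Z]_y ,
\end{equation}
where $\nabla^{tan}$ denotes the derivatives in the directions tangent to the sphere.

Let $\nabla^S$ be the intrinsic covariant derivative on $\partial B_y$. As $Y$ is tangential, $|\nabla^{tan}Y|^2=|\nabla^SY|^2+y^{-2}|Y|^2$, and $Y$ is divergence free on the sphere. The Ricci curvature of the sphere is $2y^{-2}$. Commuting derivatives and using \eqref{i1}, we find
\[
\int_{\partial B_y}|\nabla^SY|^2\ge-\int_{\partial B_y}\langle\nabla^S_iY_j,\nabla^S_jY_i\rangle\ge\frac{2-C\eps v}{y^2}\int_{\partial B_y}|Y|^2 .
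\]
So for $Z=\chi Y$, the first term on the right of \eqref{ode} is at least $(3-C\eps v)z/y^2$. For $Z=\chi\xi$ we discard that term.

Put $f=yz$ in the first case and $p=y^2z$ in the second. Note that $f\le Ce^*$ by \eqref{i2}. In the variable $s=\log y$, \eqref{source} and \eqref{ode} give
\[
-f_{ss}+4f\le C\eps Nvb,\qquad-p_{ss}+2p_s\le C\eps^3v\beta,
\]
wherever $f>0$, respectively $p>0$.

At the inner end, $f(y_0)\le C\eps$ by \eqref{i1}, and $p(y_0)\le C\eps^2y_0$ by \eqref{i2}. At the outer end, $f(\eps)+p(\eps)\le Ce^*(\eps)\le C\eps^5$, by \eqref{i2}, \eqref{base} and the bound of $\tau$ in terms of $F$ and $\nabla F$. The maximum principle on $[y_0,\eps]$ yields
\begin{align*}
f(y)&\le C\eps\frac{y_0^2}{y^2}+C\eps^3y^2+C\eps N\int_{y_0}^\eps\min\Big(\frac yr,\frac ry\Big)^2v(r)b(r)\frac{dr}r,\\
p(y)&\le C\eps^2y_0+C\eps^3y^2+C\eps^3\int_{y_0}^\eps\min\Big(1,\frac yr\Big)^2v(r)\beta(r)\frac{dr}r .
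\end{align*}
Now $\min(y/r,r/y)^2b(r)\le b(y)$ and $\min(1,y/r)^2\beta(r)\le\beta(y)$. Therefore
\begin{equation}\label{fp}
f\le C(\eps^3+\eps N)b,\qquad p\le C\eps^3b\qquad\text{on }[y_0,\eps].
\end{equation}

\emph{Step 4. The full curvature.} Let $D_S$ be the exterior covariant derivative on $\partial B_r$. By Cartan's formula and the Bianchi identity, $D_SX$ is the restriction of $r\nabla_rF+2F$ to the sphere. The restriction of a two-form $\alpha$ has norm $|x\lrcorner*\alpha|/r$, so $|D_SX|=|\nabla_rY+Y/r|$. Also
\[
|D_S^*X|=|\nabla_jX_j|\le|\xi|+C(r^2|F|+r^3|\nabla F|).
\]
For $y_0\le r\le\eps$ and small $\eps$, the Weitzenb\"ock formula on the sphere and \eqref{i1} give $r^{-2}\int|X|^2\le\int(|D_SX|^2+|D_S^*X|^2)$. Hence
\begin{equation}\label{full}
\int_{\partial B_r}|F|^2\le C\int_{\partial B_r}\big(r^{-2}|Y|^2+|\nabla Y|^2+|\xi|^2+r^4|F|^2+r^6|\nabla F|^2\big).
\end{equation}

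Let $2y_0\le y\le\eps/4$. Take a radial cut-off function $\vartheta$ equal to $1$ on $[y,2y]$ and supported in $[y/2,4y]$. Then
\[
\int\vartheta|\nabla Y|^2=-\int\vartheta\langle Y,\Delta Y\rangle+\frac12\int|Y|^2\Delta\vartheta,\qquad|\Delta Y|\le Cr|\nabla^2F| .
\]
Multiply \eqref{full} by $\vartheta$ and integrate over $r$ and $\frac12\le t\le1$. By \eqref{i2} and \eqref{fp},
\[
\frac{e(y)^2}{b(y)^2}\le C\big[(\eps^3+\eps N)^2+(\eps^3+\eps N)N+\eps^6+\eps^4N^2\big].
\]
In the two remaining ranges we have $e\le C\eps^3b$ directly. For $y_0/2\le y\le2y_0$, this follows from \eqref{ann} and $b\ge1/(4\eps^2)$. For $\eps/4\le y\le2\eps$, it follows from \eqref{base}. Altogether,
\[
N^2\le C(\eps^6+\eps^3N+\eps N^2),
\]
so $N\le C\eps^3$ if $\eps$ is small.

For $\rho/2\le y\le\rho$ we have $b(y)\le Cy^2$. Thus \eqref{moment} gives $\cM(y)\le C\eps^6y^4$. We fix $\eps$ so small that $C\eps^2\le1$, and \eqref{claim} follows.

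Finally, summing \eqref{claim} over dyadic annuli shows that $\int_{B_y}|F(1)|^2\le C\eps^4y^2$ for every rescaled solution. By \eqref{atom}, $\mu(\{x_0\})\le C\eps^4y^2$ for all $y\le1$. So $\mu(\{x_0\})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reverse}]
Since $\tau\in L^2(M\times(0,T))$, the limit $A_0$ exists in $L^2$, and $a=A(t)-A_0$ satisfies $\|a\|_2\le\sqrt t\,\eta(t)$. The curvatures converge as distributions, so $F(t)\rightharpoonup F_{A_0}$ in $L^2$.

By Lemma \ref{noatom} and the compactness of $M$, there is $R>0$ with $\int_{B_R(x)}|F(t)|^2\le\eps_0$ for all $x$ and all small $t$. Lemma \ref{epsreg} gives $\|F(t)\|_\infty\le C/t$ for small $t$. As $F_{A_0}=F(t)-D_{A(t)}a+a\wedge a$, we get
\[
|(F(t),F(t)-F_{A_0})|\le\|\tau(t)\|_2\|a\|_2+C\|F(t)\|_\infty\|a\|_2^2\le\sqrt t\,\|\tau(t)\|_2\,\eta(t)+C\eta(t)^2 .
\]
There is a sequence $t_k\to0$ with $t_k\|\tau(t_k)\|_2^2\to0$. Along it, $\|F(t_k)\|_2\to\|F_{A_0}\|_2$. The energy is monotone, so the norms converge as $t\to0$. Hence the convergence of $F(t)$ is strong.
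\end{proof}

\section{Uniqueness and existence of weak solutions}

Let $A$ be a weak solution. Decreasing $T$, we may assume that $T$ is finite and that \eqref{class} holds with $T'=T$. Let $\cT\subset[0,T)$ be the set of times at which $A(t)$ has finite energy. It has full measure. Put $\cE(t)=\YM(A(t))$ for $t\in\cT$, and let $\cE_0$ be the essential supremum of $\cE$.

\begin{lem}\label{cont}
We have $\cE\le\cE_0$ on $\cT$. If $t_k\to t_0$ in $\cT$ and $|F_{A(t_k)}|^2dv\rightharpoonup\mu$, then $|F_{A(t_0)}|^2dv\le\mu$.
\end{lem}

\begin{proof}
Let $s<t\le s+1$ belong to $\cT$. The pair $(A(\sigma),A(s))$ induces a connection on $\End E$. It satisfies \eqref{forced}, with $H$ the left multiplication by $F_{A(\sigma)}$. Lemma \ref{compare}(a) with $u_0=I$ gives
\[
\dist(A(t),A(s))\le C(t-s)^{1/12},
\]
where $C$ depends on bounds for $\cE_0$ and $\cE(s)$. Let $t\downarrow s$ through times with $\cE(t)\le\cE_0$. Then Lemma \ref{lsc}(a) shows that $\cE(s)\le\cE_0$. So $C$ is independent of $s$, and the second assertion also follows from Lemma \ref{lsc}(a).
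\end{proof}

Call $t\in(0,T)$ \emph{regular} if, on some interval around $t$, $A$ takes values in $L^2$ and $S^*(A)$ is a smooth solution for a time-independent $W^{1,2}$ isometry $S:E'\to E$. An isometry of class $W^{1,2}$ which intertwines two smooth connections is smooth. Hence a single $S$ serves for a whole interval of regular times.

\begin{lem}\label{local}
There is $\eps_3>0$ with the following property. Let $J\subset(0,T)$ be an open interval, and suppose that for some $R>0$ we have $\int_{B_R(x)}|F_{A(t)}|^2\le\eps_3$ for all $x\in M$ and $t\in J\cap\cT$. Then every time in $J$ is regular.
\end{lem}

\begin{proof}
Let $s\in J\cap\cT$, and apply Lemma \ref{smoothing} to $A(s)$. Let $B_h(t)$ be the smooth solution with $B_h(s)=B_h$. By Lemma \ref{short}, there is $\sigma_0>0$, independent of $s$ and of small $h$, such that for $s<t\le s+\sigma_0$
\[
\int_{B_{R/4}(x)}|F_{B_h(t)}|^2\le C\eps_3,\qquad|\nabla^kF_{B_h(t)}|\le C_k(t-s)^{-1-k/2}.
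\]
Put $J_s=J\cap(s,s+\sigma_0)$. For small $\eps_3$, Lemma \ref{compare}(b) applies to the connection induced by $(A,B_h)$ on $\Hom(E_h,E)$, with $u_0=u_h$. It shows that $\dist(A(t),B_h(t))\to0$ for each $t\in J_s\cap\cT$.

By Lemma \ref{lsc}(b), $A(t)$ is gauge equivalent to a smooth connection, and $\|D_A^*F_A(t)\|_2\le C(t-s)^{-3/2}$. By \eqref{weak}, $A$ is locally Lipschitz from $J_s$ to $L^2$.

Now take $s'\in J_s\cap\cT$ and an isometry $S$ for which $S^*(A(s'))$ is smooth. Let $B(t)$ be the smooth solution starting from this connection at time $s'$. By Lemma \ref{short}, Lemma \ref{compare}(c) applies to the pair $(A,B)$ with $u_0=S$. So $S^*(A(t))=B(t)$ for all $t>s'$ in $J_s\cap\cT$, and by continuity for all $t>s'$ in $J_s$. Since $s$ and $s'$ are arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Part (ii).} Let $\Sigma$ be the set of non-regular times, which is closed in $(0,T)$. On a component $(a,b)$ of its complement, $S^*(A)$ is a smooth solution of bounded energy. By Theorem \ref{reverse}, we have $a\in\cT$, and $A$ and $F_A$ are continuous in $L^2$ on $[a,b)$. Hence
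\begin{equation}\label{mono}
\cE(t)\le\cE(a)\qquad\text{for }a\le t<b .
\end{equation}
If $b<T$, then Lemma \ref{global} shows that $b\in\cT$ and that $\cE(t)\to\cE(b)$ as $t\uparrow b$.

Suppose that $\Sigma\ne\emptyset$. Either $\Sigma=(0,T)$, or some component of the complement has an endpoint in $\Sigma$. In both cases $\Sigma\cap\cT\ne\emptyset$. Put $\cE^*=\sup_{\Sigma\cap\cT}\cE\le\cE_0$, and choose $t_0\in\Sigma\cap\cT$ with $\cE(t_0)>\cE^*-\eps_3/2$.

By \eqref{mono}, $\cE\le\cE^*$ on every component $(a,b)$ with $a>0$. A component $(0,b)$ accumulates at $t_0$ only if $b=t_0$, and then $\cE(t)\to\cE(t_0)$ as $t\uparrow t_0$. Therefore
\[
\limsup_{\cT\ni t\to t_0}\cE(t)\le\cE^* .
\]
Let $\mu$ be any weak limit of $|F_{A(t_k)}|^2dv$ with $\cT\ni t_k\to t_0$. By Lemma \ref{cont}, $\mu-|F_{A(t_0)}|^2dv$ is a nonnegative measure of mass less than $\eps_3/2$.

Choose $R$ such that $\int_{B_{2R}(x)}|F_{A(t_0)}|^2<\eps_3/2$ for all $x$. Then $\mu(B_{2R}(x))<\eps_3$ for all $x$ and all such $\mu$. By compactness, the hypothesis of Lemma \ref{local} holds on an interval around $t_0$. So $t_0$ is regular, which is a contradiction.

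Thus $\Sigma=\emptyset$. Part (ii) now follows from Theorem \ref{reverse} and \eqref{energy}, applied to $S^*(A)$.

\emph{Part (i).} Let $A^1$ and $A^2$ be weak solutions with the same initial value. By (ii), $A^i$ and $F_{A^i}$ are continuous in $L^2$. So on a compact time interval, the connection they induce on $\End E$ satisfies the hypotheses of Lemma \ref{compare}(b) for some $R$, and it is bounded in $L^2$. Apply Lemma \ref{compare}(c) with $u_0=I$ on consecutive intervals of length at most $1$. It gives $A^1(t)-A^2(t)=\nabla I=0$.

\emph{Part (iii).} Apply Lemma \ref{smoothing} to a connection $A_0$ of finite energy, and let $B_h(t)$ be the smooth solution starting from $B_h$. For a suitable $R$, Lemma \ref{short} gives bounds on all $\nabla^kF_{B_h(t)}$ for $0<t\le\sigma_0$, uniformly in small $h$. By \eqref{energy}, $\|B_h(t)-B_h(0)\|_2\le C\sqrt t$.

Cover $M$ by finitely many balls. On each ball let $S_h$ be a radial frame for $B_h(\sigma_0)$, and write $B_h(t)=d+b_h(t)$ in this frame. The forms $b_h(\sigma_0)$ are bounded in every $C^k$. Integrating \eqref{YMF} gives such bounds for $b_h(t)$ on compact subsets of $(0,\sigma_0]$. So a subsequence converges smoothly for $t>0$ to a solution $b(t)$ of bounded energy. Moreover $b_h(0)\to b(0):=\lim_{t\to0}b(t)$ in $L^2$.

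By Lemma \ref{limit}, we may assume that $u_hS_h$ converges almost everywhere to a frame in which $A_0=d+b(0)$. Therefore the limit
\[
A(t)=A_0+\lim_{h\to0}u_h\big(B_h(t)-B_h(0)\big)u_h^T
\]
exists in $L^2(M)$, and $A(t)=d+b(t)$ in each of the limiting frames. Thus $A$ is a weak solution on $[0,\sigma_0)$. By (ii) and Lemma \ref{global}, it extends to $[0,\infty)$.

It remains to check that $A(t)$ is a $G$-connection if $A_0$ is one. The group $G$ is the stabilizer of a vector in an orthogonal representation of $O(l)$; see \cite[Chapter 0, Theorem 5.2]{Br}. This vector defines a smooth section $u_0$ of the associated bundle $V$. A metric connection is a $G$-connection exactly when it makes $u_0$ parallel. By Lemma \ref{compare}(c), with $\cK$ a closed ball, $u_0$ stays parallel for all time.
\end{proof}

\section{Non-uniqueness for curvature in weak $L^2$}

The initial value in our example is the meron \cite{DFF}. It plays the role that the equator map plays for the harmonic map flow (cf. \cite{GR}).

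\begin{proof}[Proof of Theorem \ref{sharp}]
Identify $S^4$ minus two poles with $\R\times S^3$, carrying the metric $\sech^2s\,(ds^2+g_{S^3})$. Then $\cosh s$ is comparable to $1/d$. Let $\theta$ be the Maurer-Cartan form of $S^3=SU(2)$. For $A=\frac12(1+k(s,t))\theta$ we have
\[
F_A=\tfrac12k_s\,ds\wedge\theta+\tfrac14(k^2-1)\,\theta\wedge\theta,\qquad|F_A|^2=c\,\big(k_s^2+(1-k^2)^2\big)\cosh^4s
\]
with a constant $c>0$. Away from the poles, \eqref{YMF} reduces to the equivariant equation (cf. \cite{SST})
\begin{equation}\label{k}
\sech^2s\;k_t=k_{ss}+2k(1-k^2).
\end{equation}
If $k$ and $k_s$ are bounded, then $|A|\le C/d$ and $|F_A|\le C/d^2$. Cutting off at distance $r$ from the poles produces errors $O(r)$ in the formula for the curvature and in \eqref{weak}. So both hold on all of $S^4$. We let $A^1$ correspond to $k=0$.

Put $s_0(t)=4-\frac12\log t$. Define $\underline k=\frac14(1+\cos(s-s_0))$ for $|s-s_0|\le\pi$, and $\underline k=0$ elsewhere. This function is of class $C^{1,1}$ in $s$. On its support, $\sech^2s\le4e^{2\pi-8}t$ and $|\underline k_t|\le1/(8t)$. Hence, there,
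\[
\sech^2s\;\underline k_t\le\tfrac14\le\tfrac14+\underline k-2\underline k^3=\underline k_{ss}+2\underline k(1-\underline k^2).
\]
So $\underline k$ is a subsolution of \eqref{k}, and it vanishes on any bounded interval for small $t$.

Solve \eqref{k} on $[-j,j]$ with zero initial value and with boundary values $\underline k$. The solutions lie between $\underline k$ and $1$. As $j\to\infty$, a subsequence converges to a solution $k$ on $\R\times[0,\infty)$ with $\underline k\le k\le1$ and $k(\cdot,0)=0$. Extend $k$ by zero to $t<0$. After multiplying time by $\cosh^2s_1$, equation \eqref{k} is uniformly parabolic on $|s-s_1|<1$. Interior estimates therefore give $|k_s|\le C$, independently of $s_1$ and $t$.

Let $A^2$ be the corresponding connection. It is continuous in $L^2$ by dominated convergence, and $A^2(0)=A^1(0)$. If $|F_{A^2}|=|F_{A^1}|$ at some time $t>0$, then $k_s^2=k^2(2-k^2)\ge k^2$ on $\R$. Starting from a point where $k>0$, the function $k$ would grow exponentially in one direction. This contradicts $k\le1$.
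\end{proof}

\end{document}
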